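\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\GW}{\mathrm{GW}}
\DeclareMathOperator{\Hom}{Hom}
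\DeclareMathOperator{\End}{End}

\title{Bloch's conjecture for one-cycles on rational fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We prove that the transcendental Chow motive of a rational fourfold
  is a direct sum of full transcendental motives of surfaces. More
  generally, a birational map between rationally connected fourfolds
  acts on their transcendental motives as the direct sum of an
  isomorphism and of a zero map between two such sums. Combined with
  the recent proof of Bloch's conjecture for surfaces with $p_g=0$,
  this gives the generalized Bloch conjecture for rational fourfolds:
  if $h^{3,1}=0$, then the integral Chow ring is isomorphic to Deligne
  cohomology and the motive is finite dimensional. It also shows that
  a birational map between rationally connected fourfolds is
  injective, or surjective, on Abel--Jacobi trivial one-cycles exactly
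  when it is so on $H^{3,1}$. The proof uses Gromov--Witten
  correspondences modulo rational equivalence.
\end{abstract}

\section*{Introduction}

Let $X$ be a smooth projective variety over $\C$. Chow groups have
rational coefficients unless we say otherwise. We write $CH_i(X)_\AJ$
for the kernel of the Deligne cycle class map, that is, for the group
of homologically trivial $i$-cycles with trivial Abel--Jacobi
invariant. The group $CH_i(X)$ is called \emph{representable} if
$CH_i(X)_\alg=\Gamma_*CH_0(C)_\alg$ for some curve $C$ and some
correspondence $\Gamma$. Motives are covariant Chow motives, as in
\cite{KMP} and \cite{Vial}, and $M(j)=M\otimes\LL^{\otimes j}$.
Surfaces and fourfolds are smooth, projective and connected.

If the Deligne cycle class maps of $X$ are injective, then they are
surjective and $h^{p,q}(X)=0$ for $|p-q|>1$. This is a theorem of
Esnault and Levine \cite{EL}. Vial \cite[Theorem 4]{Vial} showed that
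this injectivity is equivalent to the representability of all the Chow
groups, and that it forces $\h(X)$ to be a sum of Lefschetz motives
and of twisted $\h_1$'s of intermediate Jacobians. The generalized
Bloch conjecture predicts that the condition on Hodge numbers is
enough for all of this. In \cite{Vial} the passage from surjectivity
back to injectivity is made under the assumption that $\h(X)$ is
finite dimensional in the sense of Kimura \cite{Kimura}. The purpose
of this paper is to remove that assumption for rational fourfolds.
\medskip

For surfaces, the prediction is Bloch's conjecture:
\begin{itemize}
\item[(B)] \emph{If $S$ is a surface with $p_g(S)=0$, then
    $CH_0(S)_\AJ=0$.}
\end{itemize}
It was proved by Bloch, Kas and Lieberman \cite{BKL} for surfaces not
of general type, and it is proved for all surfaces in the recent
preprint \cite{OAI}. (A proof has also been announced by
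Guletski\u{\i}; see \cite[5.7]{HN}.) Rationally connected threefolds
have representable Chow groups \cite{BS,GG}, so among rationally
connected varieties the problem starts in dimension four.

Let then $X$ be a fourfold with $CH_0(X)$ representable. Once Vial's
projectors have been split off, what is left of $\h(X)$ has the form
$t(X)(1)$, where $t(X)$ is a direct summand of a sum of transcendental
motives $t_2(S)$ of surfaces (see lemma \ref{split}). We call $t(X)$
the \emph{transcendental motive} of $X$. It satisfies
\begin{equation}\label{real}
  CH_0(t(X))=CH_1(X)_\AJ \quad\text{and}\quad H^{2,0}(t(X))=H^{3,1}(X).
\end{equation}
One would like to deduce $t(X)=0$ from $h^{3,1}(X)=0$. Statement (B)
does not apply, since the surfaces involved may have large geometric
genus, and a direct summand of $t_2(S)$ without cohomology is not
known to vanish. The difficulty is already there when $X$ is rational.
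Weak factorization gives an isomorphism
$t(X)\oplus\bigoplus t_2(S_i)\simeq\bigoplus t_2(S'_j)$, but no
cancellation law is known for Chow motives. We show that the
isomorphisms which come from birational geometry do cancel, one whole
surface at a time.

\begin{maintheorem}\label{thm1}
  Let $\varphi:X\dashrightarrow X'$ be a birational map between
  fourfolds with representable $CH_0$. There exist a motive $M$,
  surfaces $S_i$ and $S'_j$, and decompositions
  $$t(X)\simeq M\oplus\bigoplus_{i=1}^a t_2(S_i),\qquad
    t(X')\simeq M\oplus\bigoplus_{j=1}^b t_2(S'_j)$$
  in which the graph of $\varphi$ acts as $\id_M\oplus0$. In
  particular, if $X$ is rational then
  $$t(X)\simeq\bigoplus_{i=1}^a t_2(S_i)\quad\text{and}\quad
    CH_1(X)_\AJ\simeq\bigoplus_{i=1}^a CH_0(S_i)_\AJ.$$
\end{maintheorem}

For morphisms no assumption on zero-cycles is needed.

\begin{maintheorem}\label{thm2}
  Let $p:Y\to X$ be a birational morphism between arbitrary fourfolds.
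  There exist surfaces $S_i$ and a direct summand $N$ of a sum of
  twisted motives of curves such that
  $$\h(Y)\simeq\h(X)\oplus N\oplus\bigoplus_{i=1}^a t_2(S_i)(1),$$
  the projection to $\h(X)$ being $p_*$.
\end{maintheorem}

These two theorems are independent of (B). They are what allows (B) to
be applied, and we get the following.

\begin{maintheorem}\label{thm3}
  Let $X$ be a rational fourfold, or more generally a fourfold
  birational to one whose Chow groups are all representable. The
  following are equivalent.
  \begin{enumerate}
  \item $h^{3,1}(X)=0$.
  \item The cycle class map $CH_2(X)\to H_4(X,\Q)$ is surjective.
  \item $CH_i(X)_\AJ=0$ for all $i$.
  \item $CH_i(X)$ is representable for all $i$.
  \item $\h(X)$ is a direct sum of Lefschetz motives and of twisted
    $\h_1$'s of abelian varieties.
  \end{enumerate}
  These conditions imply that $\h(X)$ is finite dimensional. When $X$
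  is rational, they also imply that the Deligne cycle class maps with
  integral coefficients are all bijective.
\end{maintheorem}

\begin{maintheorem}\label{thm4}
  Let $\varphi:X\dashrightarrow X'$ be a birational map between
  fourfolds with representable $CH_0$, for instance rationally
  connected fourfolds. Then
  $\varphi_*:CH_1(X)_\AJ\to CH_1(X')_\AJ$ is injective (resp.\
  surjective) if and only if $\varphi_*:H^{3,1}(X)\to H^{3,1}(X')$ is.
  If $X$ is rational, then the first map is zero if and only if the
  second one is.
\end{maintheorem}

We do not prove the generalized Bloch conjecture for all rationally
connected fourfolds with $h^{3,1}=0$. For such a fourfold, theorem
\ref{thm4} shows that the answer depends only on its birational class.
\medskip

Here is the idea of the proof. Moduli spaces of stable maps of genus
zero define self-correspondences of $X$, and these generate a
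subalgebra $A(X)$ of $\End(t(X))$. We show in theorem \ref{blowup}
that blowing up a surface $S$ replaces $A(X)$ with exactly
$A(X)\times\Q\cdot\id_{t_2(S)}$. Every blow-up thus produces an
idempotent which is central and primitive in the algebra. Two such
idempotents are equal or orthogonal, and this takes the place of a
cancellation law.

The cohomological side of this picture is due to others. Kulikov
\cite{Kulikov} proposed to adapt the argument of Clemens and Griffiths
\cite{CG} to fourfolds by means of transcendental lattices of
surfaces. The indecomposability he needed is false in general
\cite{ABB}. A motivic version of his reduction, conditional on finite
dimensionality and on an indecomposability conjecture, was given by
Guletski\u{\i} \cite{Gul}; see also \cite{BP} for the motive $t(X)$ of
a cubic fourfold. Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}
discovered that Gromov--Witten theory, through Iritani's blow-up
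formula \cite{Iritani}, keeps the contributions of the different
centres apart. The closest earlier result is Gu\'er\'e's
\cite[Propositions 24--26]{Guere}: the transcendental lattice of a
rational fourfold is an orthogonal sum of transcendental lattices of
surfaces. Our $A(X)$ is an analogue, modulo rational equivalence, of
the algebra used there. Results in cohomology cannot detect a motive
without cohomology, which is what theorem \ref{thm3} has to exclude.
We therefore use neither the quantum product nor Iritani's formula,
and argue directly with virtual localization in Chow groups. The
recursion on a master space that we use is modelled on the one of Fan
and Lee \cite{FL}; for the determination of the numerical invariants
of a blow-up see \cite{HLR,Fan}. \medskip

The first section defines the action of correspondences on
transcendental motives. The second section introduces the algebra
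$A(X)$ and computes it for a blow-up. Theorems \ref{thm1} and
\ref{thm2} are proved in the third section, and theorems \ref{thm3}
and \ref{thm4} in the fourth, which ends with examples and with a
birational invariant.

\section{Transcendental motives}

\paragraph{Curves and surfaces.}
A cycle of dimension $k$ on $V\times V'$ is a morphism
$\h(V)\to\h(V')(\dim V-k)$. We say that a motive is \emph{of curve
  type} if it is a direct summand of a finite sum of motives
$\h(C)(j)$, with $C$ a curve. Such a motive has representable Chow
groups, injective Deligne cycle class maps, and no Hodge numbers with
$|p-q|>1$.

If $S$ is a surface, then $\h(S)$ is the sum of a motive of curve type
and of the motive $t_2(S)=(S,\pi_S)$, see \cite{Murre,KMP}. The
idempotent $\pi_S$ is symmetric, it acts on cohomology as the
projector onto the transcendental part of $H^2(S)$, and
$CH_*(t_2(S))=CH_0(S)_\AJ$. We say that a motive is
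\emph{transcendental} if it is a direct summand of a finite sum of
motives $t_2(S)$. The following facts are essentially in \cite{KMP}.

\begin{lemma}\label{basic}
  Let $T$ and $T'$ be transcendental and let $N$ be of curve type.
  \begin{enumerate}
  \item[(i)] $\Hom(T,T'(j))=0$ for $j<0$.
  \item[(ii)] Every composite $T\to N\to T'$ is zero.
  \item[(iii)] A morphism $T\to T'$ which is zero on $CH_0$ is zero.
    In particular $T=0$ if $CH_0(T)=0$.
  \item[(iv)] A direct summand of $T\oplus N$ is the direct sum of a
    transcendental motive and of a motive of curve type.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For (i)--(iii) we may take $T=t_2(S)$, $T'=t_2(S')$ and
  $N=\h(C)(j)$. Let $Y$ be a smooth projective variety. The idempotent
  $\pi_S\otimes\Delta_Y$ acts as zero on $H^0(S\times Y)$, on
  $H^1(S\times Y)$ and on the Hodge classes in $H^2(S\times Y)$. Hence
  it kills every cycle of codimension at most $1$ on $S\times Y$. This
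  gives (i). It also gives $\Hom(T,N)=0$ if $j\leq0$ and
  $\Hom(N,T')=0$ if $j\geq1$, whence (ii). By the argument of Bloch
  and Srinivas \cite{BS}, a morphism as in (iii) is supported on
  $D\times S'$ for a curve $D\subset S$. It factors through
  $\h(\widetilde D)(1)$, where $\widetilde D$ is the normalization,
  and so it vanishes by (ii).

  For (iv), let $e$ be an idempotent of $T\oplus N$, let $\pi$ be the
  projector onto $T$, and put $a=\pi e\pi$. By (ii), $a$ is an
  idempotent. Then $eae$ is an idempotent whose image is isomorphic to
  the image of $a$, and $e'=e-eae$ is an idempotent with
  $\pi e'\pi=0$. It follows that $e'\pi e'$ has square zero.
  Therefore $e'(1-\pi)e'$ is an automorphism of the image of $e'$. As
  it factors through $N$, this image is of curve type.
\end{proof}

\paragraph{Fourfolds.}
In order to prove theorems \ref{thm1} and \ref{thm2} together, we work
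over a base $B$ which is either a point or a fourfold. A connected
smooth projective variety $V$ with a morphism $p:V\to B$ is called
\emph{admissible} in each of the following cases:
\begin{itemize}
\item $\dim V\leq2$;
\item $B$ is a point and $V$ is a fourfold with $CH_0(V)$
  representable;
\item $B$ is a fourfold and $p$ is birational.
\end{itemize}
We put $r_V=\Delta_V-p^*p_*$ in the last case and $r_V=\Delta_V$ in
the other two.

We shall use weak factorization \cite[Theorem 0.1.1]{AKMW} in the
following form. If $Y\to X$ is a birational morphism of smooth
projective varieties, there is a chain $X=V_0,V_1,\ldots,V_l=Y$ of
smooth projective varieties, all with birational morphisms to $X$, in
which one of any two neighbours is the blow-up, over $X$, of the other
along a smooth connected centre of codimension at least $2$. (In
loc.\ cit.\ each $V_i$ maps to one of the two ends, hence here to
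$X$.)

\begin{lemma}\label{split}
  If $V$ is an admissible fourfold, then
  $(V,r_V)\simeq t(V)(1)\oplus N_V$ with $t(V)$ transcendental and
  $N_V$ of curve type.
\end{lemma}

\begin{proof}
  By lemma \ref{basic}(iv) it suffices to show that $(V,r_V)$ is a
  direct summand of $N\oplus\bigoplus_i\h(S_i)(1)$, with $N$ of curve
  type. If $B$ is a fourfold, this follows from weak factorization and
  the blow-up formula.

  If $B$ is a point, then by \cite{BS} we have
  $\Delta_V=\Gamma_1+\Gamma_2$, where $\Gamma_1$ factors through a
  motive of curve type and $\Gamma_2$ factors through $\h(D)(1)$ for a
  disjoint union $D$ of smooth projective threefolds. The transpose
  ${}^t\Gamma_2$ factors through $\h(D)$. Now
  $\Delta_V-\Gamma_2\circ{}^t\Gamma_2$ factors through a motive of
  curve type, while $\Gamma_2\circ{}^t\Gamma_2$ factors through a
  morphism $\h(D)\to\h(D)(1)$. The latter is a $2$-cycle on
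  $D\times D$, so it factors through $\bigoplus_i\h(S_i)(1)$, where
  the $S_i$ resolve the components of its support.
\end{proof}

We fix such a splitting for every admissible fourfold. When $B$ is a
point it gives (\ref{real}). We put $t(V)=t_2(V)$ if $V$ is a surface
and $t(V)=0$ if $\dim V\leq1$.

\paragraph{The action of correspondences.}
Let $V$ and $V'$ be admissible. A \emph{correspondence over $B$} is a
class $\gamma\in CH_*(V\times V')$, not necessarily homogeneous, which
is supported on $V\times_BV'$. These classes are stable under
composition, and $r_V$ is one of them. If $V$ and $V'$ have dimension
$2$ or $4$, the component of $\gamma$ of \emph{middle dimension}
$\frac12(\dim V+\dim V')$ induces, by inclusion and projection, a
morphism
$$\tau(\gamma):t(V)\to t(V').$$
In the other cases we put $\tau(\gamma)=0$. If $B$ is a point and
$\gamma$ is a $4$-cycle on a product of two fourfolds, then under
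(\ref{real}) $\gamma$ and $\tau(\gamma)$ act in the same way.

\begin{proposition}\label{functor}
  Let $\gamma\in CH_*(V\times V')$ and $\gamma'\in CH_*(V'\times V'')$
  be correspondences over $B$ between admissible varieties. Then
  $\tau(\gamma'\circ\gamma)=\tau(\gamma')\circ\tau(\gamma)$.
\end{proposition}

\begin{proof}
  We may suppose that $\gamma$ and $\gamma'$ are homogeneous, that $V$
  and $V''$ have dimension $2$ or $4$, and that $\gamma'\circ\gamma$
  has middle dimension; otherwise both sides vanish. Decomposing
  $\h(V')$, we write $\tau(\gamma'\circ\gamma)$ as a sum of at most
  three terms.

  The first has the form $t(V)\to t(V')(i)\to t(V'')$. It is
  $\tau(\gamma')\circ\tau(\gamma)$ if $i=0$. If $i\neq0$ it vanishes
  by lemma \ref{basic}(i), and then $\tau(\gamma)=0$ too. The second
  factors through a motive of curve type and vanishes by lemma
  \ref{basic}(ii).

  The third occurs only when $B$ and $V'$ are fourfolds. It is induced
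  by $\alpha'\circ\alpha$, where $\alpha=p'_*\circ\gamma\circ r_V$,
  $\alpha'=r_{V''}\circ\gamma'\circ p'^*$ and $p':V'\to B$. The cycle
  $\alpha$ is supported on the graph of $p:V\to B$. If it is nonzero,
  its dimension is therefore less than $\frac12(\dim V+4)$. This is
  clear if $V$ is a surface. If $V$ is a fourfold, a $4$-cycle on the
  graph is a multiple of $p_*$, and $p_*\circ r_V=0$. The same applies
  to $\alpha'$. Since $\alpha'\circ\alpha$ has middle dimension, one
  of $\alpha$ and $\alpha'$ is zero.
\end{proof}

\paragraph{Blow-ups.}
Let $V$ be an admissible fourfold and let $\sigma:\tV\to V$ be the
blow-up of a smooth connected subvariety $Z$ of dimension at most $2$,
with exceptional divisor $E$. Consider the idempotents
$$e_V=\tau(\sigma^*\sigma_*)\quad\text{and}\quad e_Z=1-e_V$$
of $t(\tV)$. The maps $\tau(\sigma^*)$ and $\tau(\sigma_*)$ identify
$t(V)$ with the image of $e_V$. If $\dim Z\leq1$ then $e_Z=0$. If $Z$
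is a surface, view $[E]$ as a cycle on $Z\times\tV$. The blow-up
formula says that
\begin{equation}\label{manin}
  {}^t[E]\circ[E]=-\Delta_Z\quad\text{and}\quad
  [E]\circ{}^t[E]=[E\times_ZE]=\sigma^*\sigma_*-\Delta_{\tV},
\end{equation}
so that $\tau([E])$ and $-\tau({}^t[E])$ identify $t(Z)$ with the
image of $e_Z$. In all cases
$$t(\tV)=t(V)\oplus t(Z).$$
If $F,F'\in\{V,\tV,Z\}$ and $\gamma$ is a correspondence over $B$ from
$F$ to $F'$, we use this to regard $\tau(\gamma)$ as an endomorphism
of $t(\tV)$. This convention respects composition.

\begin{lemma}\label{scalar}
  We have $\tau(\gamma)\in\Q e_V+\Q e_Z$ in the following two cases.
  \begin{enumerate}
  \item[(i)] $\gamma$ is supported on $F\times_VF'$.
  \item[(ii)] $F=F'=Z$, and $\gamma$ is supported on a closed set of
    pairs of rationally equivalent points of $Z$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (i) The identifications above are given by correspondences over $V$.
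  So we may take $F=F'=\tV$, with $\gamma$ a $4$-cycle on
  $\tV\times_V\tV=\Delta_{\tV}\cup(E\times_ZE)$. If $Z$ is a surface,
  both components are irreducible of dimension $4$ and we conclude by
  (\ref{manin}). Otherwise a cycle on $E\times_ZE$ factors through a
  twist of $\h(E)$, which is of curve type.

  (ii) We may suppose that $Z$ is a surface and that $\gamma$ is a
  $2$-cycle. Let $d\in\Q$ be its degree over the first factor. Then
  $\gamma_*[z]=d[z]$ for $z$ general, so $\gamma-d\Delta_Z$ acts as
  zero on $CH_0(Z)$. Lemma \ref{basic}(iii) gives
  $\tau(\gamma)=d\,e_Z$.
\end{proof}

\section{The algebra $A(V)$}

\subsection{Setup}

Let $V$ be a smooth projective variety, let $\beta$ be a numerical
class of curves on $V$ and let $m\geq2$. We denote by $\Mb_m(V,\beta)$
the stack of stable maps of genus $0$ and class $\beta$ with $m$
marked points. It carries a virtual class in its Chow group
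\cite{Behrend}. Let $\pi$ be its universal curve, $f$ the universal
map, $\ev_i$ the evaluation maps and $\psi_i$ the cotangent classes. A
\emph{tautological class} $\xi$ is a polynomial with rational
coefficients in the operational classes
$$\psi_i,\qquad \ev_i^*a\ \ (a\in CH^*(V)),\qquad
  \mathrm{ch}_k(R\pi_*f^*L)\ \ (L\in\mathrm{Pic}\,V).$$
To these data we attach the \emph{Gromov--Witten correspondence}
$$\GW(V,\beta,\xi)=(\ev_1,\ev_2)_*\big(\xi\cap[\Mb_m(V,\beta)]^\vir\big)
  \in CH_*(V\times V).$$
From now on all varieties map to $B$, and \emph{we only consider
  classes $\beta$ with zero image in $B$}. The Gromov--Witten
correspondences are then correspondences over $B$.

\begin{definition}
  If $V$ is an admissible fourfold, $A(V)$ is the unital
  $\Q$-subalgebra of $\End(t(V))$ generated by the
  $\tau(\GW(V,\beta,\xi))$, for all $m$, $\beta$ and $\xi$.
\end{definition}

Everything rests on the next statement.

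\begin{theorem}\label{blowup}
  Let $\tV$ be the blow-up of an admissible fourfold $V$ along a
  smooth connected subvariety $Z$ of dimension at most $2$. Inside
  $\End(t(V)\oplus t(Z))$ we have
  $$A(\tV)=A(V)\times\Q e_Z.$$
\end{theorem}

\subsection{Localization on a master space}

Choose a line bundle $L$ on $V$. Let $P$ be the $\PP^1$-bundle which
compactifies the total space of $L$, with $\Gm$ scaling the fibres.
Let $W$ be the blow-up of $P$ along the copy of $Z$ in the zero
section. The group $\Gm$ acts on $W$, and the projection $W\to V$ is
invariant. There are three fixed components:
\begin{itemize}
\item the section at infinity, a copy of $V$ with normal bundle
  $L^{-1}$;
\item the strict transform of the zero section, a copy of $\tV$ with
  normal bundle $\sigma^*L(-E)$;
\item the section of the exceptional divisor defined by
  $L|_Z\subset N_{Z/V}\oplus L|_Z$, a copy of $Z$.
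\end{itemize}
Let $\lambda$ be the equivariant parameter. Equivariant tautological
classes on $\Mb_m(W,\beta)$ are defined as above, using equivariant
Chow classes and linearized line bundles. For such a class $\xi$ the
cycle $\GW(W,\beta,\xi)$ is equivariant, and we compute it with the
virtual localization formula of Graber and Pandharipande \cite{GP},
which holds in Chow groups.

We recall the shape of this formula when orbits are not isolated and
may break; see \cite[\S2]{MM}. If a stable map $f:C\to W$ is fixed,
then a finite cover of $\Gm$ acts on $C$ and makes $f$ equivariant.
Cut $C$ at the nodes where the tensor product of the two tangent lines
has nonzero weight, and mark the points thus created. These nodes
persist in any fixed deformation. The pieces are stable maps, of two
kinds.
\begin{itemize}
\item A \emph{fixed piece} maps into a fixed component $F_v$. It
  varies in $M_v=\Mb_{m_v}(F_v,\beta_v)$, with its usual virtual class
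  and with virtual normal bundle $N_v=R\pi_*f^*N_{F_v/W}$.
\item A \emph{moving piece} is a chain of covers of orbit closures. It
  is nonconstant, and it is contracted by $W\to V$. It varies in an
  open and closed substack $M_v$ of the fixed locus of a stack of
  stable maps to $W$, with some virtual class and some virtual normal
  bundle $N_v$. We shall not need to know what these are.
\end{itemize}
The pieces are the vertices of a tree $\Gamma$, in which no two fixed
pieces are adjacent. The corresponding part of the fixed locus is the
quotient by $\mathrm{Aut}(\Gamma)$ of the fibre product of the $M_v$,
taken over the fixed components $F_n$ to which the cut nodes $n$ are
mapped. By the normalization sequence and the splitting of the virtual
class along nodes, its contribution to $[\Mb_m(W,\beta)]^\vir$ is
\begin{equation}\label{loc}
  \frac1{|\mathrm{Aut}(\Gamma)|}\ \prod_n
  \frac{\ev_n^*\,e(N_{F_n/W})}{-\psi_n'-\psi_n''}\ \cap\
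  \Delta^!\prod_v\frac{[M_v]^\vir}{e(N_v)}.
\end{equation}
Here $e(\cdot)$ is the equivariant Euler class, $\psi_n'$ and
$\psi_n''$ are the equivariant cotangent classes of the two branches
at $n$, and $\Delta$ is the product of the diagonals of the $F_n$.

Multiply (\ref{loc}) by $\xi$ and push it forward by $(\ev_1,\ev_2)$.
The result is a class
$$c_\Gamma\in CH_*(F_1\times F_2)[\lambda,\lambda^{-1}],$$
where $F_1$ and $F_2$ are the fixed components which receive the first
two markings. After inverting $\lambda$, $\GW(W,\beta,\xi)$ is the sum
of the images of the $c_\Gamma$ in $W\times W$.

\begin{lemma}\label{path}
  Each coefficient of $c_\Gamma$ is a linear combination of composites
  of correspondences over $B$ between fixed components. Each factor is
  either as in lemma \ref{scalar}, or is a Gromov--Witten
  correspondence $\GW(F_v,\beta_v,\xi_v)$, where $v$ is a fixed piece
  of $\Gamma$ and $F_v\in\{V,\tV\}$.
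\end{lemma}

\begin{proof}
  The restriction of $\psi_i$ or of $\ev_i^*a$ comes from the piece
  which carries the marking $i$. The restriction of $R\pi_*f^*L'$, for
  a linearized line bundle $L'$, is the sum of the same classes on the
  pieces minus the fibres of $L'$ at the cut nodes. As
  $\psi'_n+\psi''_n$ has nonzero weight, its inverse is a Laurent
  polynomial in $\lambda$ whose coefficients are polynomials in the
  ordinary cotangent classes. Finally, if $v$ is a fixed piece in $V$
  or $\tV$, then $N_{F_v/W}$ is a line bundle of weight $\pm1$ and
  \begin{equation}\label{euler}
    \frac1{e(N_v)}=\sum_{j\geq0}(\pm\lambda)^{-\chi_v-j}\,
    c_j(-R\pi_*f^*N_{F_v/W}),\qquad \chi_v=1+N_{F_v/W}\cdot\beta_v.
  \end{equation}
  Each coefficient of $c_\Gamma$ is thus a linear combination of
  push-forwards of classes $\Delta^!\prod_v\theta_v$ with
  $\theta_v\in CH_*(M_v)$, where $\theta_v$ is a tautological class
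  capped with $[M_v]^\vir$ whenever $v$ is a fixed piece in $V$ or
  $\tV$.

  Consider the path in $\Gamma$ from the first marking to the second.
  A subtree hanging off this path at a node $n$ pushes forward to a
  class $a\in CH_*(F_n)$. By the projection formula we may delete the
  subtree and insert $\ev_n^*a$ on the piece to which it was attached.
  This keeps tautological classes tautological. We are left with a
  chain of pieces, each with an incoming and an outgoing point. The
  push-forward is the composite of the correspondences
  $(\ev_{\mathrm{in}},\ev_{\mathrm{out}})_*\theta_v$ along the chain.

  All the curves are contracted in $B$, so these are correspondences
  over $B$. For a moving piece the two points have the same image in
  $V$, which is case (i) of lemma \ref{scalar}. For a fixed piece in
  $Z$ they are joined by a chain of rational curves in $Z$, which is
  case (ii). For a fixed piece in $V$ or $\tV$ we get a Gromov--Witten
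  correspondence.
\end{proof}

\begin{proposition}\label{recursion}
  Write $\{F,F'\}=\{V,\tV\}$, and suppose that $N_{F/W}$ is nef. Then
  $A(F)$ is contained in the subalgebra $R$ of $\End(t(\tV))$
  generated by $A(F')$, $e_V$ and $e_Z$.
\end{proposition}

\begin{proof}
  The projection $W\to V$ defines an invariant rational map
  $\rho:W\dashrightarrow F$, which is regular near $F$ and is the
  identity on $F$. This is obvious for $F=V$. For $F=\tV$ it holds
  because the ideal of $Z$ in $V$ generates, near $\tV$, the ideal of
  the exceptional divisor of $W$. Let $K\subset W\times F$ be the
  closure of the graph of $\rho$. For a fixed component $G$, the
  equivariant class of $K$ restricts to a class
  $K_G\in CH_*(G\times F)[\lambda]$. Its coefficients are supported on
  $G\times_VF$, and $K_F=\Delta_F$.

  Every class $a\in CH^*(F)$ is the restriction of the equivariant
  class $K^*a$ on $W$. Every line bundle on $F$ extends to a
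  linearized line bundle on $W$, with weight $0$ along $F$. Hence
  every tautological class $\xi$ for $F$ is the restriction of an
  equivariant tautological class $\widetilde\xi$ for $W$. Moreover
  distinct numerical classes of curves on $F$ remain distinct on $W$.

  Fix an ample divisor $H$ on $W$. We show that
  $\tau(\GW(F,\beta,\xi))\in R$ for all effective $\beta$, all $m$ and
  all $\xi$, by induction on $H\cdot\beta\geq0$. The class
  $$I=(K\times K)_*\GW(W,\beta,\widetilde\xi)$$
  lies in the equivariant Chow group of $F\times F$, which is
  $CH_*(F\times F)[\lambda]$. So it contains no negative power of
  $\lambda$. On the other hand, localization gives
  $$I=\sum_\Gamma K_{F_2}\circ c_\Gamma\circ{}^tK_{F_1}.$$
  One term of this sum comes from the tree $\Gamma_0$ which consists
  of a single fixed piece in $F$. By (\ref{euler}) it is equal to
  $$(\pm\lambda)^{-\chi}\,\GW(F,\beta,\xi)+
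    (\text{lower powers of }\lambda),\qquad
    \chi=1+N_{F/W}\cdot\beta.$$
  Because $N_{F/W}$ is nef, we have $\chi\geq1$. Therefore
  $\GW(F,\beta,\xi)$ is, up to sign, the coefficient of
  $\lambda^{-\chi}$ in the sum of the other terms.

  A tree $\Gamma\neq\Gamma_0$ either is a single fixed piece in $F'$
  or in $Z$, or contains a moving piece. In both cases all its fixed
  pieces in $F$ satisfy $H\cdot\beta_v<H\cdot\beta$. (When $\beta=0$
  there are none.) By lemmas \ref{path} and \ref{scalar}, proposition
  \ref{functor} and the induction hypothesis, $\tau$ maps every
  coefficient of $K_{F_2}\circ c_\Gamma\circ{}^tK_{F_1}$ into $R$.
\end{proof}

\subsection{Proof of theorem \ref{blowup}}

We first check that $e_Z\in A(\tV)$. We may suppose that $Z$ is a
surface. Let $\ell$ be the class of a fibre of $E\to Z$. The curves of
class $\ell$ are exactly these fibres, and their normal bundle is
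$\mathcal O^{\oplus2}\oplus\mathcal O(-1)$. Hence $\Mb_2(\tV,\ell)$ is
unobstructed and is equal to $E\times_ZE$. By (\ref{manin}),
$$\tau(\GW(\tV,\ell,1))=-e_Z.$$

Now take $L$ trivial. The normal bundle of $V$ in $W$ is trivial, so
proposition \ref{recursion} applies with $F=V$ and gives
$A(V)\times\Q e_Z\subseteq A(\tV)$.

Take next $L$ such that $L\otimes\mathcal I_Z$ is globally generated.
Then $\sigma^*L(-E)$ is nef, so proposition \ref{recursion} applies
with $F=\tV$ and gives the reverse inclusion. \qed

\section{Birational maps}

\subsection{Birational morphisms: proof of theorem \ref{thm2}}

Let $p:Y\to X$ be a birational morphism, over $B$, of admissible
fourfolds. We identify $t(X)$ with the image of the idempotent
$e=\tau(p^*p_*)$ of $t(Y)$.

\begin{proposition}\label{morphism}
  There are nonzero, mutually orthogonal idempotents $e_1,\ldots,e_a$
  of $t(Y)$ with sum $1-e$ such that
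  \begin{itemize}
  \item $A(Y)=A(X)\times\Q e_1\times\cdots\times\Q e_a$;
  \item the image of each $e_i$ is isomorphic to $t_2(S_i)$ for a
    surface $S_i$.
  \end{itemize}
\end{proposition}

\begin{proof}
  The statement holds for $Y=X$. By weak factorization it is enough to
  consider a blow-up $\tV\to V$ over $X$, with centre $Z$, and to show
  that the statement holds for $V\to X$ if and only if it holds for
  $\tV\to X$.

  Suppose that it holds for $V$. By theorem \ref{blowup} it holds for
  $\tV$: we add $e_Z$ to the list if $e_Z\neq0$.

  Suppose that it holds for $\tV$, with idempotents $e_1,\ldots,e_a$.
  By theorem \ref{blowup}, $e_Z$ belongs to $A(\tV)$. Since $\tV\to X$
  factors through $V$, we have $e_Ze=0$. Thus $e_Z$ is an idempotent
  of $\Q e_1\times\cdots\times\Q e_a$, and so it is the sum of some of
  the $e_i$. By theorem \ref{blowup} again, $A(V)=(1-e_Z)A(\tV)$. The
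  statement therefore holds for $V$, with the remaining $e_i$.
\end{proof}

To prove theorem \ref{thm2}, take $B=X$. Then $t(X)=0$, and
$\h(Y)=\h(X)\oplus N_Y\oplus t(Y)(1)$ by lemma \ref{split}.
Proposition \ref{morphism} gives $t(Y)\simeq\bigoplus_it_2(S_i)$. \qed

\subsection{Proof of theorem \ref{thm1}}\label{proof1}

From now on $B$ is a point. Choose birational morphisms $p:Y\to X$ and
$p':Y\to X'$ with $\varphi=p'\circ p^{-1}$. The fourfold $Y$ is
admissible because $CH_0$ is a birational invariant. Proposition
\ref{morphism}, applied to $p$ and to $p'$, gives two decompositions
$$1=e+\sum_je_j=e'+\sum_ie'_i$$
into orthogonal central idempotents of the same algebra $A(Y)$. The
images of $e$ and $e'$ are $t(X)$ and $t(X')$.

Since $e'_iA(Y)=\Q e'_i$, the idempotent $ee'_i$ is either $0$ or
$e'_i$. In the same way $e'e_j$ is either $0$ or $e_j$. Consequently
$$e=ee'+\sum_{i\,:\,ee'_i\neq0}e'_i\qquad\text{and}\qquad
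  e'=ee'+\sum_{j\,:\,e'e_j\neq0}e_j.$$
These are the required decompositions, with $M$ the image of $ee'$.
The graph of $\varphi$ is the correspondence $p'_*\circ p^*$. By
proposition \ref{functor} it acts as $e'e$, that is, as
$\id_M\oplus0$.

Suppose that the Chow groups of $X'$ are all representable, for
instance that $X'=\PP^4$. Then $\h(X')$ is of curve type by
\cite[Theorem 4]{Vial}, so $t(X')=0$ by lemma \ref{basic}(ii). Hence
$M=0$ and
\begin{equation}\label{sum}
  t(X)\simeq\bigoplus_it_2(S_i).
\end{equation}
The statement about one-cycles follows from (\ref{real}). \qed

\begin{remark}\label{rationalM}
  If $X$ is rational, then for every $\varphi$ the motive $M$ is
  itself a sum of motives $t_2(S)$. Indeed we may choose $Y$ with a
  birational morphism to $\PP^4$. Proposition \ref{morphism} then
  shows that $A(Y)$ is a product of copies of $\Q$, whose primitive
  idempotents cut out motives $t_2(S)$. The idempotent $ee'$ is a sum
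  of some of these.
\end{remark}

\section{Representability of Chow groups}

By (B) and lemma \ref{basic}(iii), a surface $S$ satisfies
\begin{equation}\label{bloch}
  p_g(S)=0\iff CH_0(S)_\AJ=0\iff t_2(S)=0.
\end{equation}
This is the only form in which (B) is used.

\subsection{From surjectivity to injectivity: proof of theorem
  \ref{thm3}}

The equivalence of $3$, $4$ and $5$ is part of \cite[Theorem 4]{Vial},
and a motive as in $5$ is finite dimensional by \cite{Kimura}. The
implications $5\Rightarrow2\Rightarrow1$ are clear. Suppose that $1$
holds. By (\ref{sum}) and (\ref{real}) we have
$$\sum_ip_g(S_i)=h^{3,1}(X)=0.$$
Each $t_2(S_i)$ then vanishes by (\ref{bloch}). So $t(X)=0$, the
motive $\h(X)$ is of curve type, and $3$ holds.

It remains to treat integral coefficients. For a smooth projective
variety $V$, let $\mathrm{Ker}(V)$ and $\mathrm{Cok}(V)$ be the kernel
and the cokernel of the total integral Deligne cycle class map
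$$\bigoplus_iCH^\Z_i(V)\to\bigoplus_iH^{\mathcal D}_{2i}(V,\Z(i)).$$
The blow-up formula holds integrally, and compatibly, on both sides.
Blowing up a centre $Z$ therefore adds copies of $\mathrm{Ker}(Z)$ to
$\mathrm{Ker}(V)$ and copies of $\mathrm{Cok}(Z)$ to
$\mathrm{Cok}(V)$. If $\dim Z\leq2$, then $\mathrm{Cok}(Z)=0$ and
$\mathrm{Ker}(Z)$ is the Albanese kernel, which is torsion free by
Roitman's theorem \cite{Roitman}. Thus $\mathrm{Cok}$ and the torsion
subgroup of $\mathrm{Ker}$ are birational invariants of fourfolds, and
they vanish if $X$ is rational. Under condition $3$ the group
$\mathrm{Ker}(X)$ is torsion, hence zero. \qed

\subsection{Proof of theorem \ref{thm4}}

We use the decompositions of theorem \ref{thm1}. The kernel of
$\varphi_*$ is $\bigoplus_iCH_0(S_i)_\AJ$ on $CH_1(X)_\AJ$, and it is
$\bigoplus_iH^{2,0}(S_i)$ on $H^{3,1}(X)$. By (\ref{bloch}), one of
these groups vanishes if and only if the other does. The cokernels are
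treated in the same way, with the surfaces $S'_j$. The images are
$CH_0(M)$ and $H^{2,0}(M)$, and if $X$ is rational the same argument
applies to them by remark \ref{rationalM}. \qed

\subsection{Examples and further consequences}

\begin{examples}
  If $V$ is a threefold with $CH_0(V)$ representable, then $\h(V)$ is
  of curve type \cite{GG}, and so is $\h(V\times\PP^1)$. Theorem
  \ref{thm3} therefore shows that the following fourfolds have
  representable Chow groups and finite dimensional motive.
  \begin{itemize}
  \item Rationally connected fourfolds which are birationally ruled
    and have $h^{3,1}=0$.
  \item Fourfolds birational to $S\times\PP^2$, with $S$ any surface,
    which have $h^{2,0}=h^{3,1}=0$.
  \end{itemize}
  If a rational fourfold has $h^{p,q}=0$ for $p\neq q$, then its
  motive is a sum of Lefschetz motives and its integral Chow ring is
  isomorphic to its even integral cohomology.
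\end{examples}

\begin{corollary}
  Let $p:Y\to X$ be a birational morphism of arbitrary fourfolds with
  $h^{3,1}(Y)=h^{3,1}(X)$. Then $\h(Y)$ is the sum of $\h(X)$ and of a
  motive of curve type. In particular $p_*:CH_i(Y)_\AJ\to CH_i(X)_\AJ$
  is bijective for all $i$, and $\h(Y)$ is finite dimensional if and
  only if $\h(X)$ is.
\end{corollary}

\begin{proof}
  The surfaces in theorem \ref{thm2} have $p_g=0$. Apply
  (\ref{bloch}).
\end{proof}

\begin{remark}
  Theorem \ref{thm3} for rational fourfolds implies (B), so the use of
  (B) cannot be avoided. Given a surface $S$, project it generically
  to $\PP^4$, blow up the finitely many double points, and then blow
  up the strict transform of the image. The result is a rational
  fourfold $X$ with $t(X)\simeq t_2(S)$.
\end{remark}

We end with an analogue for Chow motives of the Griffiths component of
the intermediate Jacobian of a threefold. Let $X$ be a fourfold with
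$CH_0(X)$ representable. Call a nonzero central idempotent $e$ of
$A(X)$ a \emph{surface idempotent} if $eA(X)=\Q e$ and if the image of
$e$ is isomorphic to $t_2(S)$ for some surface $S$. Distinct surface
idempotents are orthogonal, so by (\ref{bloch}) there are at most
$h^{3,1}(X)$ of them. Let $t^\circ(X)$ be the kernel of their sum.

\begin{corollary}
  The Chow motive $t^\circ(X)$ is a birational invariant of $X$. It is
  zero if $X$ is rational, and it is equal to $t(X)$ if
  $h^{3,1}(X)=0$.
\end{corollary}

\begin{proof}
  By theorem \ref{blowup}, the surface idempotents of $A(\tV)$ are
  those of $A(V)$, together with $e_Z$ if it is nonzero. Hence
  $t^\circ(\tV)\simeq t^\circ(V)$, and we conclude by weak
  factorization.
\end{proof}

\end{document}
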